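\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\pf}[1]{\medskip\noindent{\it #1.}\ }
\newcommand{\done}{\hfill$\Box$\medskip}
\newcommand{\eps}{\varepsilon}

\title{A finite basis for the forcing order on pseudo--Anosov $n$--braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Handel, every pseudo--Anosov $3$--braid forces $\sigma_1\sigma_2^{-1}$.
We find what replaces this braid for an arbitrary number of strands.
Every pseudo--Anosov $n$--braid forces a braid with at most $20n$ strands from one explicit pseudo--Anosov family, whose members are rotations composed with a full twist of two adjacent strands.
This family comes from the magic $3$--manifold, and the forcing order on it is two copies of a Farey order.
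When the prongs at the boundary are not rotated, no extra strands are needed: the braid forces one of the braids $\beta_{m,m'}$ of Hironaka and Kin with exactly $n$ strands.
\end{abstract}

\section{Introduction}

Let $P$ be an invariant set of $n$ interior points for an orientation preserving homeomorphism $f$ of the disk.
The isotopy class of $f$ relative to $P$ determines a conjugacy class in the $n$--braid group modulo its center.
This is the {\it braid type} of $P$, and $f$ is said to {\it exhibit} it.
We allow $P$ to consist of several orbits.
A braid type $\beta$ {\it forces} $\gamma$, written $\beta\succeq\gamma$, if each homeomorphism exhibiting $\beta$ exhibits $\gamma$.
Boyland introduced this order as the two--dimensional counterpart of Sharkovskii's, see \cite{B3,Los}.

On the interval, an orbit of odd period $n>1$ always forces a period $n$ orbit of one explicit shape, up to reflection, namely the \v{S}tefan cycle \cite{St}.
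In the disk there are infinitely many pseudo--Anosov braid types for each $n\ge3$, and one would like a finite list of explicit ones such that each of them forces a member of the list.
For $n=3$ Handel \cite{Han} showed that $\sigma_1\sigma_2^{-1}$ alone is such a list.
Kin \cite{Kin} deduced that a pseudo--Anosov orbit of period $3$ forces all horseshoe braid types and all the braids
$$\beta_{m,m'}=\sigma_1\cdots\sigma_m\,\sigma_{m+1}^{-1}\cdots\sigma_{m+m'}^{-1}\qquad(m,m'\ge1)$$
of \cite{HK}.
For larger $n$ the order has been described inside special families \cite{dCH,Kin}, but to our knowledge no such list was known.
We give one for every $n$.

Let $r=p/q\in(0,1)$ be in lowest terms.
Its {\it Farey interval} $I(r)$ is the closed interval between its two Farey parents.
Place $q$ equally spaced points on a circle about the center of the disk.
Let $R_r$ be the rotation by $2\pi r$, and let $\tau$ be the right--handed full twist of two adjacent points about the arc of the circle between them.
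For $\eps=\pm1$ we denote the braid type of $R_r\tau^\eps$ by $\mu^\eps_r$, and we call it {\it magic} if $2\le p\le q-2$.
A magic braid type is a single orbit, and it is pseudo--Anosov (Lemma~\ref{lem_magic}).
The name refers to the result of Kin and Takasawa \cite{KT} that its mapping torus, with the center removed, is the magic manifold.
Some of these braids have the least dilatation for their number of strands \cite{TZ}.

Our main theorem holds with no condition on the pseudo--Anosov braid.

\begin{thm}\label{thm_main}
Every pseudo--Anosov braid type with $n$ strands forces a magic braid type with at most $20n$ strands.
\end{thm}

The second theorem keeps the number of strands.

\begin{thm}\label{thm_eight}
Let $\beta$ be a pseudo--Anosov braid type with $n$ strands whose pseudo--Anosov representative fixes the prongs at the boundary.
(Equivalently, the fractional Dehn twist coefficient is an integer.)
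Then $\beta\succeq[\beta_{m,m'}]$ for some $m,m'\ge1$ with $m+m'+1=n$.
\end{thm}

The hypothesis holds whenever the boundary has a single prong.
In particular the case $n=3$ is the result of Handel quoted above, for which we obtain a new proof.

The magic braid types are ordered as follows.

\begin{thm}\label{thm_farey}
For magic braid types, $\mu^\eps_r\succeq\mu^{\eps'}_{r'}$ if and only if $\eps'=\eps$ and $r'$ lies in the interior of $I(r)$.
\end{thm}

This third statement is close to known ones.
Farey intervals entered the subject in Boyland's work on twist maps and annulus maps \cite{B1,B2}, and de Carvalho and Hall \cite{dCH} treat an overlapping family of horseshoe braids.
We include it because, together with Theorem~\ref{thm_main}, it gives a theorem of Sharkovskii type.

\begin{cor}\label{cor}
Suppose that $f$ has an invariant set of $n$ points with pseudo--Anosov braid type.
Then there are a sign $\eps$ and an open interval $J\subset(0,1)$ of length at least $1/(100n^2)$ such that $f$ has a periodic orbit of type $\mu^\eps_r$ for every rational $r\in J$.
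\end{cor}

We have not optimized the constant $20$; by Theorem~\ref{thm_farey} it cannot be less than $1$.
Theorems~\ref{thm_main} and \ref{thm_farey} also show that two magic braids with disjoint Farey intervals force no common pseudo--Anosov type.
So, unlike on the interval, no finite union of totally ordered families can take the place of the magic family.

We find our orbits near loops made of stable and unstable separatrices.
Such loops are the basic objects of Rom--Kedar \cite{RK} and Collins \cite{Co}.
To obtain a suitable loop we use Fried's change of cross section \cite{Fr}, maximal unlinked sets of fixed points as in \cite{LC}, and the matching procedure of Gale and Shapley \cite{GS}.
The periods are then bounded by counting singularities.

\section{Preliminaries}

Section~\ref{sub_pA} collects standard facts.
Sections~\ref{sub_eight} and \ref{sub_fib} describe the two families of braids.
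In Section~\ref{sub_arms} we construct periodic orbits whose braid types can be read from a closed curve, and Section~\ref{sub_rings} provides the loops along which they will run.

\subsection{Pseudo--Anosov maps}\label{sub_pA}

We collapse the boundary of the disk to a point $\infty$.
A pseudo--Anosov braid type is then represented by a map $f$ of $S^2$ with dilatation $\lambda$, whose $1$--pronged singularities lie in $P\cup\{\infty\}$, see \cite{FLP}.
Let $\kappa(x)$ be the number of prongs at $x$; it is $2$ at a regular point.
The unstable separatrices of one point are regarded as a single leaf.
A leaf contains at most one periodic point, and each infinite half--leaf is dense.
A fixed point is {\it unrotated} if $f$ preserves each of its separatrices.
Its index is then $1-\kappa$, and a rotated fixed point has index $1$.

We have $\sum_{x\in S^2}(2-\kappa(x))=4$.
For an open disk $F$ bounded by stable and unstable segments with interior angles $\theta_j$, the Gauss--Bonnet formula reads
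\begin{equation}\label{GB}
\sum_{x\in F}(2-\kappa(x))+\sum_j(1-\theta_j/\pi)=2.
\end{equation}

\begin{thm}[\cite{AF,Hal,B3}]\label{thm_stable}
Let $g$ be pseudo--Anosov relative to a finite set $V$, and let $Q$ be a periodic orbit of $g$ outside $V$.
Every homeomorphism isotopic to $g$ relative to $V$ has an orbit $Q'$ such that $V\cup Q'$ has the same braid type as $V\cup Q$, with $Q'$ corresponding to $Q$.
\end{thm}

So it suffices to find the required orbits in the pseudo--Anosov map.

\subsection{Figure--eight braids}\label{sub_eight}

A closed curve in $S^2$ with exactly one transverse double point has three complementary regions: two {\it lobes} and the {\it outer region}.
Parametrize the curve so that the loops around the lobes have lengths $m+\frac12$ and $m'+\frac12$.
Put $m+m'+1$ points on it at unit spacing, and move each one to the next.
We call this motion $E(m,m')$.
Changing the two lengths, with their sum fixed, does not change the braid until they become integers, at which moment two points collide.

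The motion can be performed in two halves: the $m+1$ points around one lobe turn by one step, and then the $m'+1$ points around the other lobe turn by one step in the opposite sense.
Hence, when $\infty$ is in the outer region, $E(m,m')$ is $[\beta_{m,m'}]$ or $[\beta_{m',m}]$.

We use the following description of its pseudo--Anosov representative $g$, which is read from the graph map in \cite[Section~3]{HK} and \cite[Section~3]{Kin}.
The map $g$ has exactly three fixed points.
One is $\infty$, which is $1$--pronged.
The others are the {\it centers} $c_1,c_2$, which rest in the two lobes during the motion and have $m+1$ and $m'+1$ prongs.
The remaining singularities are the moving points, which are $1$--pronged.

If two fixed points of a map of $S^2$ are blown up to circles, we get a map of the annulus.
We call these two points its {\it ends}.
The ends of $R_r\tau^\eps$ are the center of the disk and $\infty$.

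\begin{lem}\label{lem_eight}
\begin{description}
\item{(1)} With one end in the outer region and the other in the lobe of length $m+\frac12$, the motion $E(1,m)$ is $R_{\pm1/(m+2)}\tau^{\eps}$. The signs do not depend on $m$.
\item{(2)} With one end in each lobe, $E(T-1,T+1)$ is $R_{\pm2/(2T+1)}\tau^\eps$ for some $\eps$.
\end{description}
\end{lem}

\pf{Proof}
(1) Shorten the loop of length $\frac32$.
When its length passes $1$, the braid changes by a full twist of two consecutive points.
After that the loop holds at most one point at a time and can be removed, which leaves a rotation.

(2) Draw the curve so that it winds twice around the annulus, with constant angular speed on each loop.
If both lengths are $T+\frac12$, the motion is a rotation.
While the lengths stay in $(T,T+1)$, two distinct parameters with the same angle differ by a number in $(T,T+1)$, so the points keep their cyclic order.
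Hence the collision at length $T$ is between adjacent points, and passing it inserts $\tau^{\pm1}$.
\done

\subsection{Change of fibration}\label{sub_fib}

Let $f$ be a pseudo--Anosov map with two chosen ends.
Its suspension is a flow on $N=\mathbb T^2\times[0,1]$.
The classes of the closed orbits, including those in $\partial N$, span a closed cone $\mathcal C\subset H_1(N;\mathbb R)$.
This is the cone over the rotation interval of $f$, and every primitive integral class in $\mathcal C$ is represented by a closed orbit \cite{B2}.

By Fried's theorem (\cite{Fr}, \cite[Expos\'e~14]{FLP}), a primitive class $\omega\in H^1(N;\mathbb Z)$ is positive on $\mathcal C\setminus\{0\}$ if and only if it is dual to a cross section.
The section is an annulus, and its return map is pseudo--Anosov with the same singular orbits.
A fibration of a link complement is determined up to isotopy by its cohomology class \cite{Th}.
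Therefore the braid type of a closed orbit for this return map depends only on $\omega$ and on the isotopy class of the orbit as a knot in $N$.

Let $u,w$ be a basis of $H_1(N;\mathbb Z)$.
Take a closed geodesic of class $u+w$ in $\mathbb T^2\times\{\frac12\}$, and an arc across its complement which splits it into loops of classes $u$ and $w$.
Give the two strands at the ends of this arc a full twist of sign $\eps$ about it.
We call the resulting knot $K^\eps(u,w)$.

\begin{lem}\label{lem_magic}
For each primitive $\omega$ with $\omega(u),\omega(w)>0$, the knot $K^\eps(u,w)$ is the closed braid of a map $R_r\tau^\eps$ with $\omega(u+w)$ strands.
The rotation numbers of $u$ and $w$ are the Farey parents of $r$.
These braids are pseudo--Anosov in the annulus, and they are the return maps of a single flow, whose cone lies in the cone spanned by $u$ and $w$.
Magic braid types are pseudo--Anosov in the disk, with the same representative.
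\end{lem}

\pf{Proof}
An arc of a fiber between two adjacent strands of the geodesic splits $v=u+w$ into a basis on which $\omega$ is positive.
Any basis with sum $v$ has the form $\{u+jv,w-jv\}$, and positivity gives $j=0$.
This proves the first two claims.

If $\omega(u)=\omega(w)=1$ and one end is counted as a strand, the braid is $\sigma_1^2\sigma_2^{-1}$ or its mirror image, which is pseudo--Anosov.
All the classes under consideration are fibered classes of the knot complement, and they are the rational rays of an open convex cone.
Hence they lie over one open fibered face \cite{Th}, and they are dual to sections of one flow \cite[Expos\'e~14]{FLP}.
This gives the bound on the cone.

For $\sigma_1^2\sigma_2^{-1}$ each end has one prong, whose orbit must therefore have class $u$ or $w$.
For general $\omega$, each end then has $\omega(u)$ or $\omega(w)$ prongs.
Both numbers are at least $2$ exactly when $2\le p\le q-2$, and in that case the center need not be marked.
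\done

\subsection{Arms, chords and periodic orbits}\label{sub_arms}

An {\it arm} is a compact initial segment of a stable separatrix of an unrotated fixed point.
The fixed point is its {\it base}, and the other endpoint is its {\it tip}.
On an arm of length $L$, the point at distance $\ell$ from the base has {\it depth} $\log_\lambda(L/\ell)$.
Thus $f$ increases depth by $1$, and it preserves both sides of the arm.
The points of depth less than $1$ form the {\it head}.

Let $S$ be a union of arms on distinct separatrices.
A {\it chord} is a nonsingular unstable segment which meets $S$ exactly in its two endpoints, neither of them a base.
A {\it critical segment} is an unstable segment from a singular point, a base or a tip to the next point of $S$.
Cutting along $S$ and the critical segments leaves finitely many flat rectangles, each filled by parallel chords of equal length.
Since $f(S)\subset S$, we have the following principle.
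\begin{quote}
$(*)$ If the interior of an unstable segment misses $S$, then so does the interior of its preimage, and the interior of its image meets $S$ only in heads.
\end{quote}

An integer $d\ge1$ is a {\it bound} for a side of an arm if no critical segment ends on that side at depth $\ge d$.
The chords leaving that side at depth $\ge d$ then lie in one rectangle, which runs along the adjacent unstable separatrix of the base.
Moreover:
\begin{quote}
$(**)$ If $d$ is a bound, the chords leaving at depth $\ge d+1$ end in a head.
\end{quote}
Otherwise the preimage of such a chord would be a shorter chord of the same rectangle.

A {\it route} is a cyclic sequence of data $(a_j,t_j)$.
Here $a_j$ is a point of a head together with a choice of side, and the $t_j$ are positive integers, not all equal to $1$.
We require that a chord $C_j$ leave $f^{t_j}(a_j)$ on the chosen side and end at $a_{j+1}$.
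It may arrive there from either side.

\begin{lem}\label{lem_orbit}
For each route there are periodic points $\xi_j\notin S$ with $f^{t_j}(\xi_j)=\xi_{j+1}$, and unstable segments $\alpha_j$ from $a_j$ to $\xi_j$ on the chosen sides, with the following properties.
The segments $f^i(\alpha_j)$, $0\le i<t_j$, meet $S$ only at their initial points, and $f^{t_j}(\alpha_j)\subset C_j\cup\alpha_{j+1}$.
\end{lem}

\pf{Proof}
Let $I_j$ be the unstable segment from $a_j$, on the chosen side, to the first point which is singular or lies in $S$.
The segment $f^{t_j}(I_j)$ starts along $C_j$ and ends at a singular point or in $f(S)$.
As $a_{j+1}\notin f(S)$, it passes through $a_{j+1}$, and it contains $I_{j+1}$ for either choice of side.
These covering relations give periodic points $\xi_j\in I_j$, and the last inclusion follows.

The interior of $f^{t_j}(\alpha_j)$ meets $S$ at most in $a_{j+1}$, so it misses $f(S)$.
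Hence the interiors of the earlier iterates miss $S$.
Finally, a periodic point in $S$ is a base.
If $\xi_j$ were a base and $t_j\ge2$, then $a_j$ would be interior to $f(\alpha_j)$, which we have just excluded.
\done

We call the segments $f^i(\alpha_j)$, $0\le i<t_j$, {\it tethers}.
Suppose that the orbit $Q$ of $\xi_1$ has exactly $\sum t_j$ points.
Then distinct tethers lie in distinct leaves, and so do distinct chords $C_j$.
After a change of coordinates we may draw the tethers as short transversals to the arms, with a length which depends only on $j$ and which we may choose.
The $j$th {\it track} is the arc parallel to the arm which starts at $\xi_j$, passes through $f(\xi_j),\dots,f^{t_j-1}(\xi_j)$, and stops on $C_j$.
Let $\delta$ be the closed curve which, for each $j$ in turn, follows the $j$th track and then the leaf of $C_j$ up to $\xi_{j+1}$.

Let $W$ be a finite set of fixed points containing the bases.
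We say that $S$ is {\it untwisted relative to} $W$ if $f$ is isotopic to the identity through maps which fix $W$ and the directions of the arms at their bases.
This is automatic if there is one base and $|W|\le2$.

\begin{lem}\label{lem_curve}
Suppose that $|Q|=\sum t_j$ and that $S$ is untwisted relative to $W$.
Then the isotopy class of $f$ relative to $Q\cup W$ is obtained by moving each point of $Q$ along $\delta$ to the next one, with $W$ at rest.
The motion along the tracks takes place first, and the motion along the chords second.
\end{lem}

\pf{Proof}
Let $G$ be the union of $S$ and the tethers.
We define an isotopy $h_s$ from the identity, supported near $G\cup\bigcup C_j$.
First slide the arms into themselves by one unit of depth, carrying the tethers along.
This moves the last tether of the $j$th track onto the beginning of $C_j$.
Then stretch that tether along its leaf until it equals $f^{t_j}(\alpha_j)$.
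Nothing obstructs the stretching, because the heads and the $\alpha_j$ have been vacated.
The isotopy fixes $W$ and the directions of the arms, it moves $Q$ as described, and we can arrange that $h_1=f$ on $G$.

Now $h_1^{-1}f$ fixes $G$ pointwise, and each component of $G$ is a tree containing exactly one point of $W$.
The class of such a map relative to $G\cup W$ is determined by its class relative to $W$ and the directions of the arms.
The latter class is trivial by assumption.
\done

\subsection{Rings}\label{sub_rings}

A {\it link} is an initial segment of an unstable separatrix of a base which ends at a tip and whose interior misses $S$.
A {\it ring} consists of arms $A_1,\dots,A_s$, with union $S$, and links $U_i$ from the base of $A_i$ to the tip of $A_{i+1}$, with indices modulo $s$.
We require that $A_i$ and $U_i$ be adjacent separatrices, and that the quadrants between them all lie on the same side of the closed path $A_1U_1A_2U_2\cdots$.

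That side is the {\it inner} side.
On it the path bounds an open disk $F$, the {\it face} of the ring.
The angle of $F$ at each base is $\pi/2$.
A tip is {\it convex} or {\it reflex} according as the angle there is $\pi/2$ or $3\pi/2$.
It is convex exactly when the link arrives from the inner side of the arm.
If all tips are convex, we call the ring convex, and (\ref{GB}) gives
\begin{equation}\label{convex}
s=2+\sum_{x\in F}(\kappa(x)-2).
\end{equation}

\begin{lem}\label{lem_match}
Let $Y$ be a nonempty set of unrotated fixed points.
One can choose arms on all their stable separatrices and links on all their unstable separatrices so that every tip is the end of one link.
Each complementary region of the resulting graph which is a disk is the face of a ring.
\end{lem}

\pf{Proof}
Start with arbitrary arms and no links.
If an unstable separatrix has no link, follow it to its first point on an arm and cut the arm there.
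This creates a link.
If that arm already had a link, discard the old one.
The other links remain links, and an arm which has once been cut always has a link.

If the process never stopped, some arm would never be cut.
Every unstable separatrix meets that arm after a finite length, so only finitely many cutting points would be available.
This is impossible, since each step shortens $S$.
There are equally many stable and unstable separatrices, so every tip is used at the end.
The last claim holds because the two kinds of separatrices alternate around each base.
\done

\begin{lem}\label{lem_convex}
The face of a ring contains the face of a convex ring whose arms are contained in the given arms.
\end{lem}

\pf{Proof}
Suppose that the tip of $A_i$ is reflex.
Continue $U_{i-1}$ through this tip into $F$ until it meets an arm $A_j$, necessarily from the inner side.
Cut $A_j$ there, and discard $A_i,\dots,A_{j-1}$ and their links (nothing is discarded if $j=i$).
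The result is a ring with a smaller face and fewer reflex tips.
Repeat.
\done

A set $X$ of fixed points is {\it unlinked} if $f$ is isotopic to the identity relative to $X$.
Any three fixed points are unlinked.

\begin{lem}\label{lem_ring}
Let $X$ be a maximal unlinked set with $|X|\ge3$, and fix an isotopy from the identity to $f$ relative to $X$.
Let $Y\subset X$ be the set of unrotated points whose separatrices have total rotation zero during the isotopy.
Then each point of $X\setminus Y$ lies in the face of a convex ring with bases in $Y$, and is the only point of $X$ in that face.
The arms of this ring are untwisted relative to $X$.
\end{lem}

\pf{Proof}
Blow up $X$ to obtain a compact surface of Euler characteristic $2-|X|$.
Let $\tilde f$ be the lift of $f$ to the universal cover given by the isotopy.
It has no interior fixed point, since the projection of one could be added to $X$.
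Its boundary fixed points are the directions of the separatrices at the points of $Y$.
A stable direction has index $-1$, and an unstable direction has index $0$.
The fixed point class of $\tilde f$ has the same index as the identity map, so
$$\sum_{y\in Y}\kappa(y)=|X|-2 .$$

We claim that the face $F$ of a convex ring with bases in $Y$ contains a point of $X$.
For large $t$, follow the chord leaving $f^t(a)$ on the inner side.
By $(**)$ this defines a continuous map from the closed head of $A_i$ to the head of $A_{i+1}$.
A fixed point of the composition of these maps gives a route, whose chords and tethers lie in $F$ apart from their endpoints.
If $F$ missed $X$, all of this would lift to the universal cover.
As $\tilde f$ maps each lifted arm into itself, Lemma~\ref{lem_orbit} would give an interior periodic point of $\tilde f$.
By Brouwer's theorem on orientation preserving homeomorphisms of the plane, $\tilde f$ would then have an interior fixed point.
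This proves the claim.

Apply Lemma~\ref{lem_match} to $Y$.
The graph has $|Y|$ vertices and $|X|-2$ edges, so the Euler characteristics of its complementary regions add up to $|X\setminus Y|$.
Hence at least $|X\setminus Y|$ of these regions are disks.
By Lemma~\ref{lem_convex} and the claim, each of these disks contains the face of a convex ring, and that face contains a point of $X\setminus Y$.
So each point of $X\setminus Y$ occurs in this way and is alone in its disk.
The last assertion follows from the definition of $Y$.
\done

\section{Proof of theorems}

We begin with Theorem~\ref{thm_eight}, where one arm suffices and the count is exact.

\pf{Proof of Theorem~\ref{thm_eight}}
Take an arm $A$ based at $\infty$.
Follow an unstable separatrix of $\infty$ to its first point on $A$, and cut $A$ there.
The arm and this link form a simple closed curve, which bounds open disks $F_1$ and $F_2$.
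We number them so that $F_2$ has the angle $3\pi/2$ at the tip, and we call the side of $A$ facing $F_i$ side $i$.
Let $n_i$ be the number of $1$--pronged points in $F_i$.
Then $n_1+n_2\le n$, and (\ref{GB}) gives $n_1\ge1$ and $n_2\ge2$.
Choose $t_i\ge n_i$ with $t_1+t_2=n$.

The {\it span} of a chord is the difference of the depths of its endpoints.
A chord in $F_i$, together with the part of $A$ between its endpoints, bounds a bigon in $F_i$.
By (\ref{GB}) this bigon contains a $1$--pronged point.
A chord of span greater than $1$ has an endpoint in the head, since otherwise its preimage would be a chord crossing it.

Call a point {\it generic} if its unstable leaf contains no periodic point.
Chords through generic points do not have span $1$, because an invariant leaf contains a fixed point.
A generic point of the head is {\it good on side} $i$ if the chord leaving it on side $i$ ends in the head.
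Let $a$ be a generic point of the head, and let $\gamma_t$ be the chord leaving $f^t(a)$ on side $i$.

\smallskip
(a) {\it If $t\ge1$ and $\gamma_t$ ends at a point $a'$ of the head, then $a'$ is good on the other side. The segment $f^t(\gamma_0)$ begins with $\gamma_t$, followed by the chord leaving $a'$ on that side.}

Indeed, $f(\gamma_{t-1})$ is an initial part of $f^t(\gamma_0)$.
Its endpoints have depth at least $1$ and are both approached from $F_i$, and by $(*)$ its interior meets $A$ only in the head.
So after crossing $A$ at $a'$, it must return to $F_i$ through the head.

\smallskip
(b) {\it If $a$ is good on side $i$ and $t\ge n_i$, then $\gamma_t$ has span greater than $1$ and ends in the head.}

Suppose that $\gamma_0,\dots,\gamma_t$ all had span less than $1$.
The intervals of $A$ which they span do not interleave.
They are not nested either, since each contains only one of the points $f^j(a)$.
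So there would be $t+1>n_i$ disjoint bigons in $F_i$, which is impossible.
Hence some $\gamma_j$ with $1\le j\le t$ has span greater than $1$, and it ends in the head.
If $\gamma_{j+1}$ did not end in the head, it would equal $f(\gamma_j)$ by $(*)$, and it would cross $\gamma_j$.
So it ends in the head, and its span exceeds $1$ because $j+1\ge2$.
Induction gives (b).
\smallskip

Good points exist on both sides, by (a) and $(**)$.
For a point $a$ which is good on side $i$, let $\varphi_i(a)$ be the endpoint of $\gamma_{t_i}$ in the head.
By (a) and (b), this is defined and is good on the other side.
Since chords do not cross, $\varphi_i$ reverses the order along $A$.
Therefore an orbit $a^0,a^1,\dots$ of $\varphi_2\varphi_1$ is monotone.
Let $a_1=\lim a^l$ and $a_2=\lim\varphi_1(a^l)$.

We check that $(a_1,t_1),(a_2,t_2)$ is a route.
There are finitely many rectangles, so the chords leaving $a^l$ and $\varphi_1(a^l)$ converge to paths $I_1$ and $I_2$ in unstable leaves.
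The chords leaving their images under $f^{t_1}$ and $f^{t_2}$ likewise converge to paths $C_1$ and $C_2$.
By (a), $f^{t_i}(I_i)$ begins with $C_i$ followed by $I_{3-i}$.
So there are periodic points $\xi_i\in I_i$ with $f^{t_i}(\xi_i)=\xi_{3-i}$.
Points of $F_1$ arbitrarily close to $\xi_1$ are sent into $F_2$ by $f^{t_1}$, whereas $f$ preserves both disks near $\infty$.
Hence $\xi_i\ne\infty$.
The two leaves thus avoid $\infty$ and the orbit of the tip, and they contain no singular point except possibly $\xi_1$ and $\xi_2$.
The path $f^{t_i}(I_i)$ passes a singular point at most once, and it passes $\xi_{3-i}$ after the end of $C_i$.
So $C_1$ and $C_2$ are chords, $a_1$ and $a_2$ lie in the head, and we have a route.

The orbit given by Lemma~\ref{lem_orbit} spends $t_1$ steps in $F_1$ and then $t_2$ steps in $F_2$, so it has exactly $n$ points.
In particular $a_1\ne a_2$.
The curve $\delta$ has one track on each side of $A$.
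If $a_2$ has smaller depth than $a_1$, its only double point is where $C_2$ crosses the track on side $2$, and the loops have lengths $t_1+\frac12$ and $t_2-\frac12$.
In the opposite case the lengths are $t_1-\frac12$ and $t_2+\frac12$.
When $t_1=1$, the span estimate in (b) shows that the first case occurs.
Since $t_2\ge2$, both lengths are always at least $\frac32$.
The base $\infty$ is in the outer region, and Lemma~\ref{lem_curve} completes the proof.
\done

\pf{Proof of Theorem~\ref{thm_main}}
Let $f_0$ be the pseudo--Anosov representative.
The indices of its fixed points are at most $1$ and add up to $2$, so there is a fixed point other than $\infty$.
Take these two points as ends.
Let $\omega_0$ be the class of the given fibration of $N$, and let $v$ be the total homology class of the $1$--pronged orbits in the interior of $N$.
Then $\omega_0(v)\le n$.

\medskip\noindent{\it Step 1. A section with a fixed point.}
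Choose a fraction with the least denominator $k$ in the rotation interval, and let $u\in\mathcal C$ be its primitive class.
If $k=1$, put $\omega=\omega_0$.
If $k\ge2$, let $u_1,u_2$ be the classes of its Farey parents, so that $u=u_1+u_2$.
Neither lies in $\mathcal C$, so both coordinate functions for the basis $u_1,u_2$ are positive on $\mathcal C\setminus\{0\}$.
Write $v=v_1u_1+v_2u_2$.
Then $n\ge\omega_0(v)\ge k\min(v_1,v_2)$, and we let $\omega$ be the coordinate which is smaller on $v$.

Let $f$ be the return map for $\omega$, let $e$ generate the kernel of $\omega$, and put $\nu=\omega(v)$.
In both cases
$$\omega(u)=1,\qquad k\nu\le n,\qquad|\omega_0(e)|<k .$$
As a map of $S^2$, $f$ has at most $\nu+2$ one--pronged points.
Therefore $\nu\ge2$ and
\begin{equation}\label{zeros}
\sum_{\kappa(x)\ge3}(\kappa(x)-2)\le\nu-2 .
\end{equation}

\medskip\noindent{\it Step 2. A short ring around one end.}
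We find a ring with at most $\nu$ arms whose face contains exactly one end.
Its arms will be untwisted relative to a set $W$ containing both ends, for an isotopy in which a point at rest has class $u$.

Suppose first that $\partial N$ contains a closed orbit of class $u$.
The corresponding end $x$ is then unrotated.
Apply Lemma~\ref{lem_match} to $\{x\}$.
The graph is connected, so the other end lies in the face of a ring.
This ring has at most $\kappa(x)\le\nu$ arms by (\ref{zeros}).
We take $W$ to be the set of ends.

Otherwise $f$ has a third fixed point, of class $u$.
Extend these three points to a maximal unlinked set $W=X$.
Neither end lies in the set $Y$ of Lemma~\ref{lem_ring}, since it would give a boundary orbit of class $u$.
That lemma provides a convex ring, which has at most $\nu$ arms by (\ref{convex}) and (\ref{zeros}).

In both cases we write $A_i$, $U_i$ and $F$ for the arms, links and face, $c$ for the end in $F$, and $x$ for the other end.

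\medskip\noindent{\it Step 3. A figure--eight orbit.}
In this step we count the ends among the singular points, even if they have two prongs.
Let $h_i$ be the number of critical segments from singular points which end on the inner side of $A_i$.
These points lie in $F$, so (\ref{zeros}) gives
$$\textstyle\sum h_i\le(\nu+2)+3(\nu-2)+2\le4\nu .$$
By $(*)$, a segment ending at depth $\ge j$ yields $j$ further ones by taking preimages.
So all of them end at depth less than $h_i$.

The other critical segments in $F$ are the continuations of the links $U_i$ beyond reflex tips.
Such a continuation lies in $f(U_i)$.
It does not reach the endpoint of $f(U_i)$, which is approached from the outer side, so by $(*)$ it ends in a head.
Thus $h_i+1$ is a bound for the inner side of $A_i$.
Let $B_i$ be the band filled by the chords leaving this side at depth $\ge h_i+2$.
By $(**)$ these chords end in heads, so the $B_i$ have disjoint interiors.

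Whenever the tip of $A_{i+1}$ is reflex, prolong $A_{i+1}$ along its separatrix, across $B_i$.
The added segment lies in $F$.
It does not contain the preimage of the old tip, which lies on $U_i$, so depths increase by less than $1$.
From now on we use the prolonged arms.
For them $h_i+3$ is a bound for the inner side of $A_i$, and the chords leaving that side at depth $\ge h_i+4$ end in the head of $A_{i+1}$.
At a convex tip they arrive from the inner side.
At a reflex tip they arrive on the added segment, from the outer side.

A sufficiently deep chord on an outer side stays outside $F$.
So it ends in a head, on the outer side of the original part of some arm.
This defines a map from the set of arms to itself.
Choose a cycle of this map, and renumber so that it contains $A_1$.

Consider the following cyclic list of sides: first the inner sides of $A_1,\dots,A_s$, with times $h_i+4$, and then the outer sides of the chosen cycle, starting from $A_1$, with large times.
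Each entry gives a continuous map from one closed head to the next head.
A fixed point of the composition is a route, and we let $Q$ be its orbit.
The points tethered to inner sides lie in $F$.
Those tethered to outer sides lie outside $F$, except possibly the first.
So the visits to $F$ form a single proper block, and the period of $Q$ is the sum of the times.

A double point of $\delta$ can occur only where an arriving chord crosses a track.
On an arm other than $A_1$ this does not happen.
Each arriving chord turns directly onto its own track, and a chord arriving on an added segment passes beyond the start of the outer track.
On $A_1$ the inner chord continues to the outer track, and the outer chord continues to the inner track.
Here the deeper of the two chords crosses the track which starts from the other one, and there is no further crossing.

So $\delta$ is a figure--eight.
One of its loops runs parallel to $\partial F$ inside $F$, apart from a detour at the head of $A_1$.
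Between this loop and $\partial F$ there are only thin strips along the arms and parts of the $B_i$.
Hence its lobe contains $c$ and does not contain $x$.
The base $y$ of $A_1$ is in the outer region, because $A_1$ runs towards it between the two loops.
By Lemma~\ref{lem_curve}, the motion of $Q$ is $E(m,m')$, where the loop around $c$ has length $m+\frac12=\sum(h_i+4)\pm\frac12$.
Thus $m,m'\ge1$ and
$$m\le8\nu .$$

\medskip\noindent{\it Step 4. A magic orbit.}
Let $g$ be the pseudo--Anosov representative of $E(m,m')$, with fixed points $\infty,c_1,c_2$ as in Section~\ref{sub_eight}.
If $x$ is in the outer region, then $f$ is isotopic to $g$ relative to $Q\cup\{x,c\}$, with $(x,c)$ corresponding to $(\infty,c_1)$.
If $x$ is in the second lobe, the same holds relative to $Q\cup\{y,c,x\}$, with $(y,c,x)$ corresponding to $(\infty,c_1,c_2)$.
We now construct an orbit of $g$.
This refines \cite[Theorem~1.1(2)]{Kin} by keeping track of the fixed points.

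Apply Lemma~\ref{lem_ring} to $g$ and $X=\{\infty,c_1,c_2\}$.
The formula in its proof shows that $Y=\{\infty\}$.
We get a convex ring with a single arm $A$, whose face contains $c_1$ and not $c_2$.
By (\ref{convex}), the other singularities in the face are $m$ one--pronged points.
Taking preimages as in Step~3, we see that $m+1$ is a bound for the inner side.

Put $T=m+2$.
As before there is a route $(a_1,T),(a_2,T+1)$ which uses the inner side twice.
The chord $C_2$ starts deeper than $C_1$, so $a_1$ has smaller depth than $a_2$.
The orbit is regular, because one of its tethers starts at depth $\ge m+1$.
All its points carry the same number of tethers, and this number is at most $2$.
There are $2T+1$ tethers, so the period is $2T+1$.

Draw the second track nearer to $A$ than the first.
The only double point of $\delta$ is then where $C_1$ crosses the first track on its way to $a_2$.
The loop formed by the first track and $C_1$ has length $T-\frac12$, and its lobe contains $c_1$.
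The other lobe contains the complement of the face, and so contains $\infty$ and $c_2$.
By Lemmas~\ref{lem_curve} and \ref{lem_eight}(2), the orbit has type $R_{\pm2/(2T+1)}\tau^\eps$ for either choice of the second end.
By Theorem~\ref{thm_stable}, $f$ has such an orbit too.

The Farey parents of $2/(2T+1)$ are $1/T$ and $1/(T+1)$, and a point at rest has class $u$.
So the flow has a closed orbit of knot type $K^\eps(w,w+u)$, where $w=Tu\pm e$.
We have $\omega_0(w)>(T-1)k\ge2$.
By Lemma~\ref{lem_magic}, this orbit has a magic braid type for $f_0$, whichever end is $\infty$.
Its period is
$$\omega_0(2w+u)\le(2T+3)k=(2m+7)k\le(16\nu+7)k\le20n .$$
\done

\pf{Proof of Theorem~\ref{thm_farey}}
Let $g$ represent $\beta_{1,1}$, and let $c_1$ be the center about which the three points turn positively.
By Lemmas~\ref{lem_eight}(1) and \ref{lem_magic}, the map $g$ with ends $\infty$ and $c_1$ is $R_{1/3}\tau^{\eps_0}$ for some sign $\eps_0$.
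Its rotation numbers lie in $[0,\frac12]$ about $c_1$, and in $[-\frac12,0]$ about $c_2$.

By \cite[Theorem~1.1(1)]{Kin}, $g$ has orbits of types $\beta_{1,2}$ and $\beta_{2,1}$.
Take the one which turns positively around its longer loop.
By Theorem~\ref{thm_stable}, a fixed point of $g$ other than $\infty$ serves as the center of that loop.
The rotation number about this point is $\frac14$, so it is $c_1$.
By Lemma~\ref{lem_eight}(1), the orbit has type $R_{1/4}\tau^{\eps_0}$ in the annulus.

This says that the flow of $K^{\eps}(u,w)$ contains $K^{\eps}(u,u+w)$, for one ordered basis and one sign.
Linear automorphisms of $\mathbb T^2$ and the reflection of $[0,1]$ act transitively on ordered bases with signs, so the same holds for all of them.
Thus $\mu^\eps_r$ forces $\mu^\eps_{r'}$ for both Farey children $r'$ of $r$.
Every rational in the interior of $I(r)$ is $r$ or a descendant of $r$, and sufficiency follows.

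Conversely, suppose that $\mu^\eps_r\succeq\mu^{\eps'}_{r'}$.
Since $I(r)$ contains no integer, the center is the only fixed point other than $\infty$ of the representative of $\mu^\eps_r$.
By Theorem~\ref{thm_stable} it is also the center of the orbit of type $\mu^{\eps'}_{r'}$.
So the relation holds in the annulus, and $r'\in I(r)$ by Lemma~\ref{lem_magic}.
The same applies to the children of $r'$, so $r'$ is an interior point.

It remains to compare the signs.
In the $(s,\theta)$--torus, push a short arc of the closed line $\theta=rs$ across the adjacent strand, so that two transverse crossings appear and the curve remains a graph $\theta(s)$.
The knot $(s,\theta,\dot\theta)$ is then the closed braid of $R_r\tau^\eps$, for a suitable orientation of the third axis.
It is an orbit of an equation $\ddot\theta=H(s,\theta,\dot\theta)$, with $H$ periodic in $s$ and $\theta$ and compactly supported in $\dot\theta$.
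By Theorem~\ref{thm_stable}, the time--one map of this equation exhibits $R_{r'}\tau^{\eps'}$.
The difference of two lifted solutions crosses the $\dot\theta$--axis in only one rotational sense, so all nonzero winding numbers of pairs of solutions have the same sign.
Adjacent lifted strands of the two braids wind once per period, with signs $\eps$ and $\eps'$ respectively.
Hence $\eps'=\eps$.
\done

\pf{Proof of Corollary~\ref{cor}}
By Theorem~\ref{thm_main}, $f$ exhibits a magic type $\mu^\eps_{p/q}$ with $q\le20n$.
Let $J$ be the interior of $I(p/q)$.
If the parents have denominators $a$ and $b$, then $a+b=q$, and $J$ has length $1/(ab)\ge4/q^2\ge1/(100n^2)$.
Now apply Theorem~\ref{thm_farey}.
\done

\end{document}
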